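# Anomalous condensate fluctuations of interacting Bose gases in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giorgini, Pitaevskii and Stringari predicted that the condensate number of an interacting three-dimensional Bose gas at positive temperature has variance of order $V^{4/3}$, where $V$ is the volume. We prove that condensation forces this lower bound, together with tails no lighter than exponential, for every interaction. For homogeneous gases with smooth repulsive potentials, we show that the Gibbs state contains an independent Gaussian free field phase. Consequently, "one half" of the Chatterjee–Diaconis law, scaled by the condensate fraction, is a summand of every limit law, and the lower bound holds with the predicted constant. Finally, for hard-core lattice bosons with almost every hopping in an explicit family near the nearest-neighbour one, we prove that the variance is $V^{4/3+o(1)}$.

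## 1. Introduction and results

We use units $\hbar^2/2m=k_B=1$ and write $\beta=1/T$ and $V=L^3$. For a unit vector $\varphi$, put $n(\varphi)=a^*(\varphi)a(\varphi)$. Let $\chi_k(x)=e^{2\pi ik\cdot x/L}$ for $k\in\mathbb Z^3$, and on a torus let $N_k=n(V^{-1/2}\chi_k)$. We write $\varrho(f)=\sum_if(x_i)$. Unless stated otherwise, expectations and laws of observables refer to the Gibbs state $\Gamma=e^{-\beta H}/Z$.

### 1.1 Previous work

Chatterjee and Diaconis [1] determined the condensate fluctuations of the ideal gas in the canonical ensemble. In a periodic box below the critical temperature, their theorem says that
$$\frac{N_0-\langle N_0\rangle}{TL^2}\ \xrightarrow{d}\ W+W',\qquad W=\sum_{k\in\mathbb Z^3\setminus\{0\}}\frac{1-\xi_k^2}{8\pi^2|k|^2}.\tag{1}$$
Here the $\xi_k$ are independent standard Gaussians, and $W'$ is an independent copy of $W$. Note that $\operatorname{Var}W=(32\pi^4)^{-1}\sum_{k\ne0}|k|^{-4}$. Large deviations for the ideal gas are treated in [2].

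The central question is whether this anomaly survives interactions. Giorgini, Pitaevskii and Stringari [3] predicted that it does, with half the ideal-gas variance for a dilute gas at low temperature. Meier and Zwerger [4] developed the prediction for strong interactions. With $\nu_*$ the condensate fraction, the low-temperature prediction is
$$\operatorname{Var}N_0\approx\nu_*^2\,(\operatorname{Var}W)\,T^2V^{4/3}.\tag{2}$$
This has been disputed. Other approximations give a variance of order $V$ [5], and the anomaly has been called an artifact of the approximations [6]. See [7] for a review.

The best rigorous results for interacting gases that I know of are those of Deuchert, Nam and Napiórkowski [8] and Deuchert, Napiórkowski and Ruba [9]. They find limit laws for the numbers of condensed and excited particles in the grand canonical *mean-field* gas, where the interaction has strength $1/N$ and range comparable to the box. I know of no proof of the anomaly for a fixed interaction in the thermodynamic limit. For classical rotators, a related divergence of the susceptibility follows from correlation inequalities [10].

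### 1.2 A lower bound for every interaction

Fix $M$. We allow two classes of models.

* **Continuum.** There are at most $ML^3$ bosons in $(\mathbb R/L\mathbb Z)^3$ or in $\mathbb R^3$, and $H=-\sum_i\Delta_i+U$ as a quadratic form. The potential $U$ is any symmetric measurable function of the positions that is bounded below. Dirichlet conditions, such as hard cores or walls, are allowed. We require only that $\Gamma$ exists and has finite energy.
* **Lattice.** On $(\mathbb Z/L\mathbb Z)^3$, let $H=-\sum_{x\ne x'}J^L(x-x')a_x^*a_{x'}+U$. Here $J^L$ is the periodization of a real even $J$ with $\sum_y|J(y)||y|^2\le M$, and $U$ is any real function of the occupation numbers. The operator is compressed to any set of occupation configurations with at most $ML^3$ particles.

In both cases we regard $\Gamma$ as a state on the full bosonic Fock space. Call a unit vector $\varphi$ *extended* if $L^3|\varphi|^2\le M$. In $\mathbb R^3$ the condition is instead $L^3\sum_{j\in\mathbb Z^3}|\varphi(x+Lj)|^2\le M$.

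**Theorem 1.** *Given $\beta,M,r>0$, there are $c,C,L_0>0$, depending on nothing else, with the following property. Suppose that $L\ge L_0$, that $\varphi$ is extended, and that $\langle n(\varphi)\rangle\ge2rL^3$. Then*
$$\mathbb P\big(|n(\varphi)-a|\ge xL^2\big)\ge ce^{-Cx}\qquad\text{for all }a\in\mathbb R,\ 0\le x\le cL.\tag{3}$$

Taking $x=1$ gives $\operatorname{Var}n(\varphi)\ge ce^{-C}V^{4/3}$. By the portmanteau theorem, (3) also shows that $(n(\varphi)-a_L)/s_L$ cannot have a Gaussian or constant limit for any centring $a_L$ and any scale $s_L=O(L^2)$. Thus normal fluctuations are impossible in the exact Gibbs state of a gas with an extended condensate.

The theorem covers a trapped condensate spread over the length $N^{1/3}$, as in Thomas–Fermi theory. It gives the lower bound $N^{4/3}$ predicted in [3]. The ideal gas in a harmonic trap has a narrower condensate and variance of order $N$ [1].

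Two recent preprints establish condensation in the thermodynamic limit. They prove $\liminf\langle N_0\rangle/N>0$ in the canonical ensemble at every sufficiently small fixed density $\rho$, in the following cases:

* any nonzero bounded nonnegative radial potential of finite range, with $T\le\rho^2$ [11];
* hard spheres, at a positive temperature independent of the volume [12].

Combined with these results, Theorem 1 gives **$\operatorname{Var}N_0\ge cV^{4/3}$ for these dilute gases**, for fixed $T>0$. We use [11, 12] nowhere else.

### 1.3 The explicit law and the predicted constant

Let $v\in C_c^2(\mathbb R^3)$ be even and nonnegative, with $v(0)>0$. It need not be small. Consider the canonical Gibbs state of
$$H=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)$$
on $(\mathbb R/L\mathbb Z)^3$, with $T>0$ fixed and $N/L^3\to\rho>0$. Put $\tau=TL^2$ and $\nu_*=\liminf\langle N_0\rangle/N$. Call the gas *homogeneous* if
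$$\langle N_k\rangle=o(N)\quad\text{and}\quad\langle|\varrho(\chi_k)|^2\rangle=o(N^2)\qquad\text{for each fixed }k\ne0.\tag{H}$$
This excludes a second condensate in a low mode and macroscopic phase separation.

Let $d(X,Y)$ be the supremum of $|\mathbb Eh(X)-\mathbb Eh(Y)|$ over 1-Lipschitz functions with $|h|\le1$.

**Theorem 2.**

(a) *Assume* (H). *There are random pairs $(R_L,\nu_L)\in\mathbb R\times[0,1]$, independent of $W$, such that*
$$d\big(N_0/\tau,\ R_L+\nu_LW\big)\to0,\qquad d(N_0/N,\nu_L)\to0.$$
*Every subsequential limit in law of $(N_0-a_L)/\tau$ has the form $R+\nu W$, where $W$ is independent of $(R,\nu)$ and $\nu$ is a limit in law of $N_0/N$.*

(b) *Assume* (H). *Then*
$$\liminf_{L\to\infty}\frac{\operatorname{Var}N_0}{T^2V^{4/3}}\ \ge\ \nu_*^2\operatorname{Var}W.$$

(c) *For every $\delta>0$ there is $\varepsilon>0$, independent of $v,\rho,T$, such that this lower limit is at least $\operatorname{Var}W-\delta$ whenever $\nu_*\ge1-\varepsilon$. Here* (H) *is not assumed.*

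So one of the two summands in (1) persists at any interaction strength, and the lower bound in (b) is exactly the prediction (2).

### 1.4 The exact exponent in a strongly interacting gas

Consider hard-core lattice bosons at zero chemical potential, that is, at half filling. Put $m_j=2^{-j}$, and for $y\ne0$ let
$$J_\omega(y)=\mathbf 1_{|y|=1}+\sum_{j\ge1}\omega_jm_j^4\,(-\Delta_{\mathbb Z^3}+m_j^2)^{-1}(0,y),\qquad0\le\omega_j\le\varepsilon_j:=\frac{\delta}{j(j+1)}.$$
Here $\delta\in(0,1]$ may be arbitrarily small. The added hopping is translation invariant, independent of $L$, and has second moment $6\sum_j\omega_j\le6\delta$. Give $\omega$ the product of uniform measures.

**Theorem 3.** *Fix $\beta\ge25$. There is $c>0$ such that, for almost every $\omega$ and all sufficiently large $L=2^n$,*
$$cV^{4/3}\le\operatorname{Var}N_0\le V^{4/3}(\log L)^6.$$
*The lower bound and* (3) *hold for every $\omega$, including $\omega=0$.*

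### 1.5 Scope and sources of ideas

We do not prove an upper bound in the continuum or at $\omega=0$, and we do not identify $R$. Condition (H) is a hypothesis in Theorem 2(a) and (b). Theorem 3 is unconditional.

The physical mechanism is that phase fluctuations deplete the condensate [3, 4]. Theorem 1 uses the entropy cost of a slow gauge rotation, as in the Mermin–Wagner argument of Fröhlich and Pfister [13], in the spirit of Chatterjee's lower bounds on fluctuations [14]. Theorem 2 is modelled on the Hájek–Le Cam convolution theorem [15]. Theorem 3 combines infrared bounds [16, 17] with averaging over small perturbations, a device familiar from spin glasses [18].

## 2. Three lemmas

In this section $N\ge1$ is an upper bound for the particle number. For an operator $A$ and a real function $f$, write $A_f=e^{i\varrho(f)}Ae^{-i\varrho(f)}$. The law of $n(e^{if}\varphi)$ under $\Gamma$ is the law of $n(\varphi)$ under $\Gamma_{-f}$.

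**Lemma 4 (entropy cost).** *For smooth $L$-periodic $f$, the relative entropy satisfies*
$$\operatorname{Ent}(\Gamma_f|\Gamma)\le C_0\beta N\|\nabla f\|_\infty^2,$$
*with $C_0=2$ in the continuum and $C_0=M$ on the lattice.*

*Proof.* The unitary $e^{i\varrho(f)}$ preserves the form domain, the potential energy and the von Neumann entropy. Hence
$$\operatorname{Ent}(\Gamma_f|\Gamma)+\operatorname{Ent}(\Gamma_{-f}|\Gamma)=\beta\langle H_f+H_{-f}-2H\rangle,$$
and both terms on the left are nonnegative. In the continuum, the right side is $2\beta\langle\varrho(|\nabla f|^2)\rangle$. On the lattice it is
$$2\beta\sum_{x}\sum_{y\in\mathbb Z^3}J(y)\big(1-\cos(f(x+y)-f(x))\big)\langle a_x^*a_{x+y}\rangle,$$
and $\sum_x|\langle a_x^*a_{x+y}\rangle|\le N$ by Cauchy–Schwarz. ∎

Monotonicity of relative entropy under a two-outcome measurement gives, for any projection $\Pi$,
$$\operatorname{Tr}\Pi\Gamma_f\ge q>0\quad\Longrightarrow\quad\operatorname{Tr}\Pi\Gamma\ge\exp\Big(-\frac{\operatorname{Ent}(\Gamma_f|\Gamma)+\log2}{q}\Big).\tag{4}$$

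The operators $n(e^{if}\varphi)$ do not commute for different $f$. To compare them we use the standard coherent-state (Husimi) measure.

Take any state with at most $N$ particles and a finite-dimensional subspace $\mathfrak h$ of the one-particle space. Let $\Gamma^{\mathfrak h}$ be the reduced state on the Fock space over $\mathfrak h$, and let $\Omega_u$ be the normalized coherent state at $u\in\mathfrak h$. Sample $u$ with density $\pi^{-\dim\mathfrak h}\langle\Omega_u,\Gamma^{\mathfrak h}\Omega_u\rangle$, and set $\psi(\varphi)=\langle u,\varphi\rangle$, which is linear in $\varphi$. By the coherent-state resolution of the identity, the joint laws do not change when $\mathfrak h$ is enlarged.

**Lemma 5.** *For a unit vector $\varphi$, we have $\mathbb E|\psi(\varphi)|^2=\langle n(\varphi)\rangle+1$. The laws of $|\psi(\varphi)|^2$ and $n(\varphi)$ have a coupling with mean square difference at most $N+2$.*

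*Proof.* Take $\mathfrak h=\mathbb C\varphi$ and integrate over the angle of $u$. Then $|\psi(\varphi)|^2$ has density $\sum_j\mathbb P(n(\varphi)=j)e^{-s}s^j/j!$. The $j$th Gamma density has mean and variance $j+1$. ∎

**Lemma 6 (expansion).** *Let $\varphi$ be a unit vector, and let $F$ be real with $|F|\le b$, where $b\ge1$. Let $0\le s\le b^2$ and $0<t\le1$. Put $z=\psi(\varphi)$ and*
$$\sigma^2=N^{-1}\big(\mathbb E|\psi(F\varphi)|^2+\mathbb E|\psi((F^2-s)\varphi)|^2\big).$$
*Then, with an absolute constant $C$,*
$$|\psi(e^{itF}\varphi)|^2=(1-st^2)|z|^2-2t\operatorname{Im}\big(\bar z\psi(F\varphi)\big)+\mathcal E,\qquad\mathbb E|\mathcal E|\le Cb^6Nt^2(\sigma+t).$$

*Proof.* Write
$$\psi(e^{itF}\varphi)=z+it\psi(F\varphi)-\tfrac12t^2\psi(F^2\varphi)+\psi(w),\qquad\|w\|\le t^3b^3.$$
Lemma 5 gives $\mathbb E|\psi(h)|^2\le2N\|h\|^2$ for every $h$. Expanding the square shows that
$$\mathcal E=t^2|\psi(F\varphi)|^2-t^2\operatorname{Re}\big(\bar z\,\psi((F^2-s)\varphi)\big)$$
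up to terms of $L^1$ norm at most $Cb^6Nt^3$. The two displayed terms have $L^1$ norm at most $CbNt^2\sigma$. ∎

## 3. Proof of Theorem 1

We rotate the phase in two opposite directions. At least one of the rotations lowers the condensate number by order $xL^2$, and each costs entropy $O(x)$.

Put $N=ML^3$ and $p=r/M$. Since $n(\varphi)\le N$, the hypothesis gives $\mathbb P(n(\varphi)\ge rL^3)\ge p$.

**Choice of a mode.** Since $\varphi$ is extended, Bessel's inequality gives
$$\sum_q|\chi_q\varphi\rangle\langle\chi_q\varphi|\le M$$
for any family of distinct characters. In $\mathbb R^3$, apply Bessel's inequality to the periodization of $\bar\varphi h$, for a test vector $h$, and then use Cauchy–Schwarz. Hence $\sum_q\langle n(\chi_q\varphi)\rangle\le MN$.

Fix an integer $\ell$. For $k=(1,j,0)$ with $1\le j\le\ell$, the sets $\{\pm k,\pm2k\}$ are disjoint, also modulo $L$ when $L$ is large. One of them therefore contributes at most $MN/\ell$. For this $k$, take
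$$F=\frac{\chi_k+\chi_{-k}}{\sqrt2},\qquad F^2-1=\frac{\chi_{2k}+\chi_{-2k}}2.$$
Lemma 6 applies to $\pm F$ with $s=1$, $b=\sqrt2$ and $\sigma^2\le M/\ell+4/N$.

**Two opposite rotations.** It suffices to treat $1\le x\le cL$. Put $h=xL^2$ and $t^2=16x/(rL)$, so that $rL^3t^2=16h$. Let $Y=|\psi(\varphi)|^2$ and $Y_\pm=|\psi(e^{\pm itF}\varphi)|^2$. The linear terms in Lemma 6 cancel, and
$$\tfrac12(Y_++Y_-)=(1-t^2)Y+\mathcal E,\qquad\mathbb E|\mathcal E|\le Cp^{-1}(\sigma+t)h.\tag{5}$$
Choose $\ell$ large, $c$ small, and then $L_0$ large, so that
$$t\le1,\qquad h\le rL^3/2,\qquad\mathbb P(|\mathcal E|>4h)\le p/16,\qquad(N+2)/h^2\le p/16.$$
By the last condition, the two variables coupled in Lemma 5 differ by more than $h$ with probability at most $p/16$.

If $\mathbb P(|n(\varphi)-a|\ge h)\ge p/2$, we are done. Otherwise $\mathbb P(rL^3\le n(\varphi)\le a+h)\ge p/2$. The event
$$\{rL^3/2\le Y\le a+2h,\quad|\mathcal E|\le4h\}$$
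then has probability at least $3p/8$. On this event, (5) gives
$$\min(Y_+,Y_-)\le a+2h-8h+4h=a-2h.$$
So for one choice of sign, $\mathbb P(Y_\pm\le a-2h)\ge3p/16$. For that sign, Lemma 5 gives
$$\mathbb P\big(n(e^{\pm itF}\varphi)\le a-h\big)\ge p/8.$$

By Lemma 4, $\operatorname{Ent}(\Gamma_{\mp tF}|\Gamma)\le C\beta Nt^2\ell^2L^{-2}\le C'x$. Now (4) yields
$$\mathbb P(n(\varphi)\le a-h)\ge\exp\big(-8(C'x+\log2)/p\big).$$
This proves (3). ∎

## 4. The Gibbs state contains a free field

We work in the setting of Theorem 2 and rescale positions to the unit torus. With $p_i=-i\nabla_i$,
$$K:=-\log\Gamma=\tau^{-1}\sum_ip_i^2+U+\log Z,\qquad U=\beta\sum_{i<j}v(L(x_i-x_j)).$$
Put $t=(\tau/N)^{1/2}$ and $G=\Gamma^{1/2}$. Note that $\sqrt N\ll\tau\ll N$.

Fix a cutoff $\Lambda$. Let $u_k$, $0<|k|\le\Lambda$, be the real orthonormal Fourier modes, with one cosine and one sine for each pair $\pm k$. For a real vector $y=(y_k)$, set
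$$\theta_y=\sum_{0<|k|\le\Lambda}\sqrt{\alpha_k}\,y_ku_k,\qquad\alpha_k=\frac1{8\pi^2|k|^2}.$$
Then $\int|\nabla\theta_y|^2=|y|^2/2$ and $\int\theta_y^2=\sum\alpha_ky_k^2$. For a standard Gaussian vector $\xi$, the function $\theta_\xi$ is a Gaussian free field with cutoff $\Lambda$.

**Proposition 7.** *Assume* (H). *For each $\Lambda$ there are $N$-boson states $\Gamma'=\Gamma'(L,\Lambda)$ such that*
$$\big\|\Gamma-\mathbb E\,\Gamma'_{t\theta_\xi}\big\|_1\to0\qquad(L\to\infty).$$

Here $\|\cdot\|_1$ is the trace norm, and below $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

For a fixed real trigonometric polynomial $F$, define
$$\Theta=t\varrho(F),\qquad B=\sum_i\big(p_i\cdot\nabla F(x_i)+\nabla F(x_i)\cdot p_i\big),\qquad D=N^{-1}\varrho(|\nabla F|^2).$$
Direct computation gives
$$A:=i[\Theta,K]=-(\tau N)^{-1/2}B,\qquad e^{is\Theta}Ae^{-is\Theta}=A+2sD.\tag{6}$$
Since $v\in C^2$, the eigenfunctions of $K$ lie in the Sobolev space $H^4$. The commutators below are therefore defined on them.

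The first step, a form of the classical third-moment sum rule, says that the current $A$ is almost conserved.

**Lemma 8.** *We have $\langle[A,[K,A]]\rangle\le C_F\eta_L$, where $C_F$ depends only on $F$, and $\eta_L=O(L^{-2})$ does not depend on $F$.*

*Proof.* The operator $[B,[\sum p_i^2,B]]$ is a sum over particles of one fixed second-order differential operator with smooth coefficients. As a form it is at most $C_F\sum(p_i^2+1)$.

Next, $[B,[U,B]]=4\big(\sum_i\nabla F(x_i)\cdot\nabla_i\big)^2U$. Put $w=\nabla F$. On a pair term $u(x_i-x_j)$, the squared vector field gives
$$(w(x_i)-w(x_j))^{\mathsf T}\,\nabla^2u\,(w(x_i)-w(x_j))+\big((w\cdot\nabla w)(x_i)-(w\cdot\nabla w)(x_j)\big)\cdot\nabla u.$$
Both $w$ and $w\cdot\nabla w$ are Lipschitz. In the original coordinates, it follows that
$$[B,[U,B]]\le C_F\beta\sum_{i<j}\tilde v(x_i-x_j),\qquad\tilde v(x)=|x||\nabla v(x)|+|x|^2|\nabla^2v(x)|.$$
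The inequality of the lemma thus holds with
$$\eta_L=(\tau N)^{-1}\Big(\beta\langle H\rangle+N/\tau+\beta\Big\langle\sum_{i<j}\tilde v(x_i-x_j)\Big\rangle\Big).$$

It remains to show that the bracket is $O(N)$. Tile the torus by equal cubes with side of order one, small enough that $v\ge v(0)/2$ for any two points of a cube. If $n_Q$ counts the particles in the cube $Q$, then
$$\sum_{i<j}\tilde v(x_i-x_j)\le C\sum_Qn_Q^2\le C'\Big(N+\sum_{i<j}v(x_i-x_j)\Big).$$
Finally, Jensen's inequality gives $e^{\beta\langle H\rangle/2}\le Z(\beta/2)/Z(\beta)$. The constant trial function gives $Z(\beta)\ge e^{-CN}$. Dropping the interaction gives
$$Z(\beta/2)\le\prod_{k\ne0}\big(1-e^{-2\pi^2\beta|k|^2/L^2}\big)^{-1}\le e^{CL^3}.$$
Thus $\langle H\rangle=O(N)$. ∎

**Lemma 9.** *Assume* (H), *and let $D_0=\int|\nabla F|^2$. Then $\|G_{tF}G_{-tF}-e^{-D_0}\Gamma\|_1\to0$.*

*Proof.* We first show that $Y:=i[\Theta,G]+\frac12AG$ satisfies $\|Y\|_2\to0$. Work in an eigenbasis of $K$, with eigenvalues $E_n$, and put $g_n=e^{-E_n/2}$. Then $A_{mn}=i(E_n-E_m)\Theta_{mn}$. By the mean value theorem,
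$$(i[\Theta,G])_{mn}=i(g_n-g_m)\Theta_{mn}=-\tfrac12g_*A_{mn}$$
for some $g_*$ between $g_m$ and $g_n$. Hence $|Y_{mn}|\le\frac12|A_{mn}||g_m-g_n|$. Using $(\sqrt a-\sqrt b)^2\le\frac14(a-b)\log(a/b)$, we obtain
$$\|Y\|_2^2\le\frac1{16}\sum_{m,n}|A_{mn}|^2(E_m-E_n)(g_n^2-g_m^2)=\frac1{16}\langle[A,[K,A]]\rangle\to0.$$
These sums converge absolutely, because $A$ is a first-order operator and $\Gamma$ has all energy moments.

Write $G(s)=G_{stF}$ and $Y(s)=Y_{stF}$. Since $\Theta$ is bounded, $G(s)$ is differentiable in Hilbert–Schmidt norm. By (6),
$$\dot G(s)=-\tfrac12(A+2sD)G(s)+Y(s).$$
Differentiate $P(s)=G(s)G(-s)$, using the adjoint of this formula for the first factor. The two terms containing $A$ cancel, and
$$\dot P(s)=-2sG(s)DG(-s)+Y(s)^*G(-s)-G(s)Y(-s).$$
We have $\|G(s)\|_2=1$, and $D$ commutes with $\Theta$. Therefore
$$\|\dot P(s)+2sD_0P(s)\|_1\le2\|Y\|_2+2\langle(D-D_0)^2\rangle^{1/2},\qquad0\le s\le1.$$
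The last term tends to zero by (H), since $|\nabla F|^2$ is a trigonometric polynomial with mean $D_0$. Integrating the derivative of $e^{D_0s^2}P(s)$ over $[0,1]$ proves the lemma. ∎

*Proof of Proposition 7.* Abbreviate $G[y]=G_{t\theta_y}$ and $\Gamma[y]=\Gamma_{t\theta_y}$. Apply Lemma 9 to $F=\theta_{(y-y')/2}$ and conjugate. For fixed $y,y'$, this gives
$$G[y]\,G[y']=e^{-|y-y'|^2/8}\,\Gamma\big[\tfrac{y+y'}2\big]+o(1)\tag{7}$$
in trace norm. The Gaussian densities $\phi_y$, with mean $y$ and identity covariance, obey the same rule exactly:
$$\sqrt{\phi_y}\sqrt{\phi_{y'}}=e^{-|y-y'|^2/8}\,\phi_{(y+y')/2}.\tag{8}$$

Fix $\varepsilon>0$. The Fourier transform of $\sqrt{\phi_0}$ never vanishes, so its translates span a dense subspace of $L^2$. We can thus choose a finite real combination $h=\sum_ic_i\sqrt{\phi_{y^i}}$ with
$$\int h^2=1,\qquad\int_{|y|>\varepsilon}h^2\le\varepsilon.$$
Put $X=\big(\sum_ic_iG[y^i]\big)^2$, a positive operator. With $w_{ij}=c_ic_je^{-|y^i-y^j|^2/8}$ and $y^{ij}=(y^i+y^j)/2$, equations (7) and (8) give
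$$X=\sum_{i,j}w_{ij}\Gamma[y^{ij}]+o(1),\qquad h^2=\sum_{i,j}w_{ij}\phi_{y^{ij}}.$$
In particular $\operatorname{Tr}X\to\sum w_{ij}=1$. The state $\Gamma'=X/\operatorname{Tr}X$ therefore satisfies
$$\mathbb E\,\Gamma'_{t\theta_\xi}=\sum_{i,j}w_{ij}\,\mathbb E\,\Gamma[y^{ij}+\xi]+o(1)=\int h(y)^2\,\Gamma[y]\,dy+o(1).$$

By Lemma 4 and Pinsker's inequality, $\|\Gamma[y]-\Gamma\|_1\le2\|\nabla\theta_y\|_\infty\le C_\Lambda|y|$. The integral is thus within $(C_\Lambda+2)\varepsilon$ of $\Gamma$. Let $\varepsilon$ tend to zero sufficiently slowly as $L\to\infty$. ∎

## 5. Proof of Theorem 2

**Part (a).** Fix $\Lambda$, and let $\psi$ be the Husimi field of the state $\Gamma'$ from Proposition 7. On the $N$-particle space,
$$\|n(e^{if}\varphi)-n(\varphi)\|\le2N\|f\|_\infty.$$
Since $t\to0$, Proposition 7 and (H) imply $\operatorname{Tr}N_k\Gamma'=o(N)$ for each $k\ne0$. By Lemma 5, $\mathbb E|\psi(h)|^2=o(N)$ for every fixed trigonometric polynomial $h$ with mean zero.

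Fix $y$, and apply Lemma 6 with $\varphi=1$, $F=-\theta_y$ and $s=\int\theta_y^2$. Both $F$ and $F^2-s$ have mean zero, so $\sigma\to0$. Also $Nt^2=\tau\gg\sqrt N$. By Lemmas 5 and 6, the law of $N_0/\tau$ under $\Gamma'_{t\theta_y}$ is at $d$-distance $o(1)$ from that of
$$\frac{|z|^2}\tau+\sum_{0<|k|\le\Lambda}\big(\gamma_ky_k-\nu\alpha_ky_k^2\big),\tag{9}$$
where
$$z=\psi(1),\qquad\nu=|z|^2/N,\qquad\gamma_k=2t\tau^{-1}\sqrt{\alpha_k}\operatorname{Im}(\bar z\psi(u_k)).$$
The joint law of these coefficients does not depend on $y$.

Integrate over $y$, using dominated convergence and Proposition 7. The law of $N_0/\tau$ under $\Gamma$ is then at distance $o(1)$ from that of (9) with $y=\xi$, where $\xi$ is *independent of $\psi$*. Dividing the same expansion by $N$ instead of $\tau$ gives $d(N_0/N,\nu)\to0$.

The $\gamma_k$ may be large, but they can be absorbed into $R_L$. We claim that for any $a\ge0$ and $\gamma\in\mathbb R$ there is a variable $\zeta$, independent of a standard Gaussian $g$, such that
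$$\gamma g-ag^2\overset d=\zeta-ag^2.\tag{10}$$
For $a=0$, take $\zeta$ to be an independent copy of $\gamma g$. For $a>0$, put $\mu=\gamma/2a$, so that $\gamma g-ag^2=a\mu^2-a(g-\mu)^2$. Then
$$\mathbb Ee^{is(g-\mu)^2}=\mathbb Ee^{isg^2}\cdot\exp\Big(\frac{\mu^2}2\Big(\frac1{1-2is}-1\Big)\Big).$$
The last factor is a compound Poisson characteristic function. This proves (10), with the law of $\zeta$ measurable in $(a,\gamma)$.

Apply (10) to each summand of (9), conditionally on $\psi$. We obtain a variable
$$R+\nu W_\Lambda,\qquad W_\Lambda=\sum_{0<|k|\le\Lambda}\alpha_k(1-\xi_k^2),$$
with the same law, in which the Gaussians are independent of $(R,\nu)$. Lemma 5 gives $\mathbb E(\nu-1)_+\to0$, so we may replace $\nu$ by $\min(\nu,1)$. Since $W_\Lambda\to W$ in $L^2$, letting $\Lambda\to\infty$ sufficiently slowly proves the first assertion.

Suppose that $(N_0-a_L)/\tau$ converges in law along a subsequence. The distance $d$ is translation invariant and $\nu_LW$ is tight, so $(R_L-a_L/\tau,\nu_L)$ is tight along it. A further subsequence gives the representation $R+\nu W$.

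**Part (b).** We may assume that the lower limit is finite. Along a subsequence attaining it, $(N_0-\langle N_0\rangle)/\tau$ is tight, so it has a limit point $R+\nu W$. By Fatou's lemma, the second moment of this variable is at most the lower limit. In particular $R\in L^2$. Independence and $\mathbb EW=0$ give
$$\mathbb E(R+\nu W)^2=\mathbb ER^2+\mathbb E\nu^2\operatorname{Var}W\ge\nu_*^2\operatorname{Var}W.$$

**Part (c).** The proofs of (a) and (b) used only (H), $\sqrt N\ll\tau\ll N$, and $\eta_L\to0$. They therefore apply to any sequence of models with these properties, even if $v,\rho,T$ vary.

Suppose (c) fails for some $\delta$. Take a counterexample for each $\varepsilon=1/j$, and a sufficiently large box in each. This gives a sequence with
$$\sqrt N\ll\tau\ll N,\qquad\eta_L\to0,\qquad\langle N_0\rangle/N\to1,\qquad\operatorname{Var}N_0/\tau^2\le\operatorname{Var}W-\delta.$$
Along it, $\langle N_k\rangle=o(N)$ for $k\ne0$. The normalized two-particle density matrix gives weight at least $2\langle N_0\rangle/N-1$ to the constant function, so it converges in trace norm to the projection onto that function. Hence
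$$N^{-2}\langle|\varrho(\chi_k)|^2\rangle\le N^{-1}+\big|\langle\overline{\chi_k(x_1)}\chi_k(x_2)\rangle\big|\to0.$$
So (H) holds, and this contradicts (b). ∎

## 6. Proof of Theorem 3

### 6.1 Spin representation

Identify the hard-core space with a spin-$\frac12$ system. For $p$ in the dual torus, put
$$\hat S^\alpha_p=V^{-1/2}\sum_xe^{-ip\cdot x}S^\alpha_x,\qquad Q_p=\sum_{\alpha=1,2}\hat S^\alpha_{-p}\hat S^\alpha_p\ge0,\qquad e(p)=2\sum_{i=1}^3(1-\cos p_i).$$
Then $\sum_pQ_p=V/2$. Up to an additive constant,
$$H=\sum_pE(p)Q_p,\qquad E(p)=e(p)+\sum_{j\ge1}\omega_jm_j^2\frac{e(p)}{e(p)+m_j^2}.\tag{11}$$

The zero-mode annihilator $a_0$ preserves the hard-core space and acts there as $b_0=V^{-1/2}\sum_xS_x^-$. Therefore $\langle N_0\rangle=\langle b_0^*b_0\rangle$, and
$$\langle N_0^2\rangle-\langle(b_0^*b_0)^2\rangle=\langle b_0^*(1-[b_0,b_0^*])b_0\rangle\in[0,2V].$$
Also $\|b_0^*b_0-Q_0\|\le\frac12$. Consequently
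$$\langle N_0\rangle\ge\langle Q_0\rangle-\tfrac12,\qquad\operatorname{Var}N_0\le2\operatorname{Var}Q_0+3V.\tag{12}$$

### 6.2 Two standard facts

Let $(A,B)=\int_0^1\operatorname{Tr}(\Gamma^sA^*\Gamma^{1-s}B)\,ds$ be the Duhamel inner product, and put $c(A)=\beta\langle[A^*,[H,A]]\rangle\ge0$. The first fact [16] is
$$\tfrac12\langle A^*A+AA^*\rangle\le(A,A)+\min\Big\{\tfrac12\sqrt{(A,A)\,c(A)},\ \tfrac1{12}c(A)\Big\}.\tag{13}$$
It follows by expanding in an eigenbasis and using $u\coth u\le1+\min(|u|,u^2/3)$.

The second fact is the infrared bound for the quantum XY model with reflection-positive couplings [16, 17]. Suppose that $J^L\ge0$ has the lattice symmetries. Suppose also that, for every coordinate reflection $\vartheta$ in planes between sites, the matrix $J^L(x-\vartheta x')$, indexed by the half torus, is positive semidefinite. Then
$$(\hat S^\alpha_p,\hat S^\alpha_p)\le\frac1{2\beta E(p)},\qquad p\ne0,\quad\alpha=1,2.\tag{14}$$

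The hypothesis holds for nearest-neighbour hopping and is preserved by positive sums. To check it for a massive Green function, take Fourier transforms in the two directions parallel to the plane. With $\vartheta x_1=1-x_1$ and $1\le x_1,x_1'\le L/2$, the kernel becomes a positive multiple of
$$\lambda^{x_1+x_1'-1}+\lambda^{L+1-x_1-x_1'}$$
for some $0<\lambda<1$. This is a sum of two positive rank-one kernels. So (14) holds for every $\omega$.

### 6.3 Condensation and the lower bound

We follow [16], checking uniformity in $\omega$. The spin commutation relations give
$$c(\hat S_p^1)=2\beta\sum_{y\ne0}J^L_\omega(y)\big(\langle S_0^2S_y^2\rangle-\cos(p\cdot y)\langle S_0^3S_y^3\rangle\big)\le C\beta.$$
Since $e\le E$ and $e\le12$, (13), (14) and the symmetry between spin components 1 and 2 imply
$$\langle Q_p\rangle\le C/e(p)\qquad(p\ne0),\tag{15}$$
uniformly in $\omega$ and $L$.

Let $\Sigma$ be the total spin of the six neighbours of the origin. Then
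$$\sum_{|y|=1}(S_0^1S_y^1+S_0^2S_y^2)=\tfrac12(S_0^+\Sigma^-+S_0^-\Sigma^+)$$
has norm $\frac12\|\Sigma^+\|=\sqrt3$. The added hopping has total mass at most $\sum_j\omega_jm_j^2\le\frac14$. Therefore
$$V^{-1}\sum_pc(\hat S_p^1)\le2\beta\Big(\frac{\sqrt3}2+\frac1{16}\Big)\le2\beta\cdot0.93.$$
The sum $I_L=V^{-1}\sum_{p\ne0}e(p)^{-1}$ converges to Watson's integral $0.2527\ldots$. By (13), (14) and Cauchy–Schwarz,
$$V^{-1}\sum_{p\ne0}\langle Q_p\rangle\le I_L/\beta+\sqrt{0.93\,I_L}\le0.496$$
for $\beta\ge25$ and large $L$. Thus $\langle Q_0\rangle\ge0.004V$. By (12), Theorem 1 applies with $M=12$. It gives (3) and the lower bound for every $\omega$.

### 6.4 The upper bound

We split the depletion into dyadic momentum scales. The fluctuation at each scale is a derivative with respect to the $\omega_j$, so it can be integrated.

For self-adjoint $A,B$, write $(A;B)=(A,B)-\langle A\rangle\langle B\rangle$. This is a positive semidefinite bilinear form. Put $A_0=0$ and, for $j\ge1$,
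$$A_j=\sum_p\frac{e(p)}{e(p)+m_j^2}Q_p,\qquad B_j=A_j-A_{j-1}.$$
For $p\ne0$, the coefficient of $Q_p$ in $B_j$ lies in $[0,48m_j^2/e(p)]$, and for $p=0$ it vanishes. By (15),
$$0\le\langle B_j\rangle\le Cm_j^2\sum_{p\ne0}e(p)^{-2}\le Cm_j^2L^4\qquad\text{for every }\omega.\tag{16}$$

By (11) and Duhamel's formula,
$$\partial_{\omega_i}\langle B_j\rangle=-\beta m_i^2(A_i;B_j).$$
Average over $\omega_i\in[0,\varepsilon_i]$, and use (16) at the two endpoints. For $1\le i\le j$, this gives
$$\big|\mathbb E_\omega(A_i;B_j)\big|\le\frac{Cm_j^2L^4}{\beta m_i^2\varepsilon_i}\le\frac{CL^4}{\varepsilon_j}.$$
Since $(B_j;B_j)=(A_j;B_j)-(A_{j-1};B_j)$, we get $\mathbb E_\omega(B_j;B_j)\le Cj^2L^4$. Here and below $C$ may depend on $\beta$ and $\delta$. The triangle inequality for the seminorm $(\mathbb E_\omega(\,\cdot\,;\,\cdot\,))^{1/2}$ now gives
$$\mathbb E_\omega(A_{2n};A_{2n})\le C\Big(\sum_{j\le2n}jL^2\Big)^2\le Cn^4L^4.$$

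For $L=2^n$ we have $m_{2n}^2=L^{-4}$, while $e(p)\ge cL^{-2}$ for $p\ne0$. Hence
$$0\le\frac V2-Q_0-A_{2n}=\sum_{p\ne0}\frac{m_{2n}^2}{e(p)+m_{2n}^2}Q_p\le CL.$$
It follows that $\mathbb E_\omega(Q_0;Q_0)\le Cn^4L^4$.

It remains to pass to the ordinary variance. If an operator $O$ acts on $s$ sites, then $[Q_0,O]$ is a sum of at most $CsV$ operators. Each acts on at most $s+1$ sites and has norm at most $C\|O\|/V$. Applying this twice to each two-site term of $H$ gives $\|[Q_0,[H,Q_0]]\|\le CV$. By (13), applied to $Q_0-\langle Q_0\rangle$, and by (12),
$$\mathbb E_\omega\operatorname{Var}N_0\le Cn^4L^4.$$
By Markov's inequality, the set of $\omega$ with $\operatorname{Var}N_0>L^4(\log L)^6$ has measure $O(n^{-2})$. The Borel–Cantelli lemma completes the proof. ∎
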